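# The De Concini–Kac–Procesi conjecture holds exactly at good roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Concini, Kac and Procesi conjectured that a simple module over a quantum group at an odd ℓ-th root of unity, lying over a conjugacy class of dimension 2d, has dimension divisible by ℓ^d. We prove that the conjecture is true if and only if ℓ is prime to the bad primes, and we find the optimal correction factor for every ℓ. For example, in type E₈ there is a simple module of dimension ℓ¹⁰⁰/5 over a class of dimension 200 whenever 5 divides ℓ. Reduction modulo p shows that the Kac–Weisfeiler divisibility conjecture fails for simple groups in the bad characteristics 3 and 5.

## 1. Introduction

Let $G$ be a simply connected simple complex group with Lie algebra $\mathfrak g$. Throughout, $\ell>1$ is odd, and prime to 3 in type $G_2$. Let $\varepsilon$ be a primitive $\ell$-th root of unity, and let $U=U_\varepsilon(\mathfrak g)$ be the simply connected De Concini–Kac quantum group. Each simple $U$-module $V$ determines a conjugacy class $\mathcal O_V\subset G$. Put $d(V)=\frac12\dim\mathcal O_V$.

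**Conjecture** [DKP1, §6.8]. $\ell^{d(V)}$ divides $\dim V$.

### Previous results

The conjecture was proved for regular classes in [DKP2], for type $A$ with $\ell$ prime in [Ca], and for spherical classes in [CCC]. Kremnizer [Kr] gave an argument for unipotent classes when $\ell$ is a prime larger than the Coxeter number.

The strongest result is Sevostyanov's [S4]. It treats all classes, under an arithmetic condition on $\ell$. The underlying construction [S1] needs $\ell$ to be prime to the denominator of the Cayley transform of a Weyl group element attached to the class. As summarized in [CS, §4], this method covers all classes when $\ell$ is prime to $n!$ in types $A_n,B_n,C_n,D_n,E_n$, and prime to 6 in types $F_4,G_2$. I know of no earlier counterexample.

The analogous conjecture for modular Lie algebras is due to Kac and Weisfeiler [KW]. Premet [Pr] proved it in good characteristic. It can fail for non-reductive groups (see [Sh]) and for $\mathfrak{sl}_2$ in characteristic 2. To my knowledge it has remained open for simple groups in the bad characteristics 3 and 5.

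### New results

Consider the following five cases. The unipotent classes are given by their Bala–Carter labels, and $\dim\mathcal O=2d$.

**Table 1.**

| $\mathfrak g$ | $p$ | $\mathcal O$ | $d$ | $f$ |
|---|---|---|---|---|
| $F_4$ | 3 | $\tilde A_2+A_1$ | 18 | 3 |
| $E_6$ | 3 | $2A_2+A_1$ | 27 | 3 |
| $E_7$ | 3 | $2A_2+A_1$ | 45 | 3 |
| $E_8$ | 3 | $2A_2+2A_1$ | 84 | 9 |
| $E_8$ | 5 | $A_4+A_3$ | 100 | 5 |

Let $b(\mathfrak g,\ell)$ be the product of the numbers $f$ over the rows of type $\mathfrak g$ with $p\mid\ell$. The empty product is 1.

**Theorem A.** For every simple $U$-module $V$, the number $\ell^{d(V)}$ divides $b(\mathfrak g,\ell)\dim V$.

**Theorem B.** For each row of Table 1 and each $\ell$ divisible by $p$, there is a simple $U$-module $V$ with $\mathcal O_V=\mathcal O$ and $\dim V=\ell^d/f$.

Together these settle the conjecture.

**Corollary.** The constant $b(\mathfrak g,\ell)$ in Theorem A is the least possible. The conjecture holds for every admissible $\ell$ in types $A,B,C,D,G_2$. In types $F_4,E_6,E_7$ it holds exactly when $3\nmid\ell$. In type $E_8$ it holds exactly when $\gcd(\ell,15)=1$.

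**Theorem C.** For each row of Table 1, let $G_k$ be the simply connected group of that type over $k=\overline{\mathbb F}_p$. Then $\operatorname{Lie}G_k$ has a module of dimension $p^d/f$ with a $p$-character whose coadjoint orbit has dimension $2d$. Thus the Kac–Weisfeiler divisibility fails.

### Method

Theorem A builds on the idea of [S1]. There one moves the central character, within its conjugacy class, to a position given by a transversal slice attached to a Weyl group element $s$. One then restricts to a subalgebra generated by negative root vectors, whose simple modules are all twists of one another, and applies an Engel theorem.

In [S1] the root vectors are modified so that these simple modules are one-dimensional, and this is what restricts $\ell$. We leave them unmodified, and obtain modules over a finite quantum torus. The centre of this torus detects the torsion of $Q/(1-s)\Lambda$, where $Q\subset\Lambda$ are the root and weight lattices. That torsion is the only obstruction to the conjecture. A deformation argument supplies the required projectivity.

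Theorem B shows that the obstruction occurs. The construction of the counterexamples and the computation of their dimensions are independent of Theorem A.

## 2. Standard facts

Fix $T\subset B\subset G$, with opposite maximal unipotent subgroup $N^-$, roots $\Phi$ and Weyl group $W$. Put $r=\dim T$ and $D=|\Phi^+|$, and write $|w|$ for the length of $w\in W$. Short roots have squared length 2, and $q_\beta=q^{(\beta,\beta)/2}$.

The $\mathbb C(q)$-algebra $U_q$ has generators $E_i,F_i,K_\mu$ ($\mu\in\Lambda$), with
$$K_\mu F_i=q^{-(\mu,\alpha_i)}F_iK_\mu,\qquad \Delta F_i=F_i\otimes K_{\alpha_i}^{-1}+1\otimes F_i .$$
Let $\mathcal A=\mathbb C[q]_{(q-\varepsilon)}$, and let $U_{\mathcal A}$ be the $\mathcal A$-subalgebra with these generators. Then $U=U_{\mathcal A}/(q-\varepsilon)$. Let $U^-\subset U$ be generated by the $F_i$, and let $\mathcal B$ be generated by $U^-$ and the $K_\mu$.

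A reduced word for the longest element orders the positive roots as $\beta_1,\dots,\beta_D$ and defines root vectors $E_\beta,F_\beta$. Facts (F1)–(F4) are from [DK, DKP1, DP]; see also the summary in [CS, §3].

**(F1)** Ordered monomials in the $F_\beta$, in either increasing or decreasing order, form a basis of $U^-$. For $a<b$, a suitable $\varepsilon$-commutator of $F_{\beta_a}$ and $F_{\beta_b}$ is a combination of monomials in the $F_{\beta_c}$ with $a<c<b$. The subalgebra $Z_0=\mathbb C[E_\beta^\ell,F_\beta^\ell,K_\mu^\ell]$ is central.

**(F2)** For $\eta\in\operatorname{Spec}Z_0$, define $t(\eta)\in T$ by $\mu(t(\eta))=\eta(K_\mu^\ell)$. For suitable nonzero $f_\beta\in\mathfrak g_{-\beta}$, put
$$x(\eta)=\exp\big(\eta(F_{\beta_D}^\ell)f_{\beta_D}\big)\cdots\exp\big(\eta(F_{\beta_1}^\ell)f_{\beta_1}\big).$$
There is an unramified covering
$$\pi:\operatorname{Spec}Z_0\to N^-B,\qquad \pi(\eta)=x(\eta)\,t(\eta)^2\,x^+(\eta).$$
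Here $x^+(\eta)\in B$ is unipotent, and equals 1 if all $\eta(E_\beta^\ell)$ vanish. The algebra $Z_0$ and the map $\pi$ do not depend on the reduced word. The $\ell Q$-grading of $Z_0$ defines an action of $T$, which $\pi$ intertwines with conjugation. If $Z_0$ acts on $V$ by $\eta$, then $\mathcal O_V$ is the class of $\pi(\eta)$.

**(F3)** The algebra $Z_{\mathcal B}=\mathbb C[F_\beta^\ell,K_\mu^\ell]$ is a Hopf subalgebra of $\mathcal B$. The map $\xi\mapsto x(\xi)t(\xi)$ is an anti-isomorphism of groups from $\operatorname{Spec}Z_{\mathcal B}$ to $N^-T$.

**(F4)** Let $z\in Z_0$ have a lift $\tilde z\in U_{\mathcal A}$. Then $[\tilde z,-]/(q-\varepsilon)$ induces a derivation of $U$ preserving $Z_0$, and this defines a Poisson bracket on $Z_0$. The differential of $\pi$ identifies the space of Hamiltonian vectors at $\eta$ with the tangent space to the conjugacy class of $\pi(\eta)$. Up to isomorphism, $U_\eta=U/(\ker\eta)U$ depends only on that class.

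Subscripts $\eta$ and $\xi$ will always denote such central quotients. The algebras $\mathcal B_\xi$ have dimension $\ell^{D+r}$ and are Frobenius [BGS].

The last fact is from [Ja, Chapters 6 and 8], together with Lusztig's integral PBW theorem.

**(F5)** The Drinfeld pairing satisfies $\langle y,ee'\rangle=\langle\Delta y,e'\otimes e\rangle$. Under it, the graded dual of Lusztig's divided power form of $U_q^+$ is the $\mathbb Z[q^{\pm1}]$-span of the ordered monomials in the $(q_\beta-q_\beta^{-1})F_\beta$. This span is a subalgebra. Over $\mathcal A$ it becomes $U^-_{\mathcal A}$.

## 3. Projective modules for the quantum Borel subalgebra

For $w\in W$ put $n_w=\big|Q/((1-w)\Lambda+\ell Q)\big|$.

**Proposition 1.** There is a dense open subset $\Omega_w\subset N^-\cap BwB$ with the following property. If $x(\xi)\in\Omega_w$, then every indecomposable projective $\mathcal B_\xi$-module has dimension
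$$\big(\ell^{\dim G-|w|}/n_w\big)^{1/2}.$$

For good $\ell$, the simple $\mathcal B_\xi$-modules were studied in [DKP3]. We need all $\ell$. The proof uses Feigin's homomorphism (see [Be]) and the familiar leading terms of quantum minors.

*Proof.* **Step 1: a quantum torus.** Write $w=s_{i_k}\cdots s_{i_1}$ with $k=|w|$, and put $\gamma_a=\alpha_{i_a}$. Let $\mathcal B_i=\mathcal B/(F_j:j\ne i)$. The iterated coproduct gives a homomorphism
$$\varphi:\mathcal B\to\mathcal B_{i_1}\otimes\dots\otimes\mathcal B_{i_k}.$$
For $k=0$, take instead the quotient by all the $F_j$.

Write $K_\mu$ also for $\varphi(K_\mu)$. We have $\varphi(F_i)=\sum_{i_a=i}X_a$, where
$$X_a=1^{\otimes(a-1)}\otimes F_{i_a}\otimes(K_{\gamma_a}^{-1})^{\otimes(k-a)}.$$
These elements satisfy
$$X_aX_b=\varepsilon^{(\gamma_a,\gamma_b)}X_bX_a\quad(a<b),\qquad K_\mu X_a=\varepsilon^{-(\mu,\gamma_a)}X_aK_\mu .$$
For $c\in(\mathbb C^*)^k$ and $t\in T$, impose the further relations $X_a^\ell=c_a$ and $K_\mu^\ell=\mu(t)$. The result is a twisted group algebra $\mathcal T_{c,t}$ of $(\mathbb Z/\ell)^k\times\Lambda/\ell\Lambda$.

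By (F3), $\varphi(F_\beta^\ell)$ is a polynomial in the $X_a^\ell$. So $\varphi$ induces a map $\mathcal B_\xi\to\mathcal T_{c,t}$, where
$$t(\xi)=t,\qquad x(\xi)=\exp(c_kf_{\gamma_k})\cdots\exp(c_1f_{\gamma_1}).$$
These products form a dense open subset of the irreducible variety $N^-\cap BwB$ [FZ].

**Step 2: the map is onto for general $c$ and every $t$.** Let $y\in U^-$. By (F5), the coefficient of $X_1^{m_1}\cdots X_k^{m_k}$ in $\varphi(y)$ is a nonzero multiple of
$$\big\langle y,E_{i_k}^{(m_k)}\cdots E_{i_1}^{(m_1)}\big\rangle .$$

Fix $a\le k$ and a dominant weight $\lambda$. Let $v$ be a lowest weight vector of the simple $U_q$-module of lowest weight $-\lambda$. Put $e_b=\langle s_{i_{b-1}}\cdots s_{i_1}\lambda,\gamma_b^\vee\rangle$. The extremal vector $v_a=E_{i_a}^{(e_a)}\cdots E_{i_1}^{(e_1)}v$ generates its weight space in the divided power lattice.

By (F5), the functional sending $e$ to the coefficient of $v_a$ in $ev$ defines an element $y\in U^-$. The lexicographically largest exponent of $\varphi(y)$ is $(e_1,\dots,e_a,0,\dots,0)$. Indeed, the pairing equals 1 at this exponent, and a larger exponent either kills $v$ or gives the wrong weight.

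Coroots are primitive in the coroot lattice, so the numbers $e_a$ have greatest common divisor 1 as $\lambda$ varies. Hence the monoid of leading exponents of $\varphi(U^-)$ generates $\mathbb Z^k$, and therefore maps onto $(\mathbb Z/\ell)^k$.

Choose $\ell^k$ elements of $\varphi(U^-)$ whose leading exponents are distinct modulo $\ell$. They are linearly independent over $\mathbb C[X_1^\ell,\dots,X_k^\ell]$. So their determinant with respect to the monomials with exponents below $\ell$ is a nonzero polynomial in $c$. Away from its zeros the map is onto. This defines $\Omega_w$.

**Step 3: every simple $\mathcal B_\xi$-module comes from $\mathcal T_{c,t}$.** Let $S$ be a simple $\mathcal T_{c,t}$-module and $S'$ a simple $\mathcal B_\xi$-module. On the $\mathcal B$-module $\operatorname{Hom}_{\mathbb C}(S,S')$, the Hopf subalgebra $Z_{\mathcal B}$ acts by the counit.

The augmentation ideal of the finite-dimensional graded algebra $U^-/(F_\beta^\ell)$ is nilpotent. As in the Engel theorem of [S1], it follows that $\operatorname{Hom}_{\mathbb C}(S,S')$ contains a line $\mathbb C_\chi$ killed by all the $F_i$, on which the $K_\mu$ act by a character $\chi$ of $\Lambda/\ell\Lambda$.

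Evaluation gives $S'\cong\mathbb C_\chi\otimes S$. This is the twist of $S$ by $F_i\mapsto F_i$, $K_\mu\mapsto\chi(\mu)K_\mu$. That automorphism descends to $\mathcal T_{c,t}$, which proves the claim. It also follows that all indecomposable projective $\mathcal B_\xi$-modules have the same dimension.

**Step 4: counting.** Consider a monomial $X^mK_{2\lambda}$, where $m\in(\mathbb Z/\ell)^k$ and $\lambda\in\Lambda/\ell\Lambda$. Put $\tau_b=\sum_{a\le b}m_a\gamma_a\in Q/\ell Q$.

The monomial commutes with all $K_\nu$ exactly when $\tau_k=0$. Given this, it commutes with $X_b$ exactly when $(\tau_{b-1}+\tau_b-2\lambda,\gamma_b)\equiv0 \pmod\ell$, that is, when
$$m_b=\langle\lambda-\tau_{b-1},\gamma_b^\vee\rangle .$$
These equations determine $m$ from $\lambda$, and give $\tau_b=(1-s_{i_b}\cdots s_{i_1})\lambda$. So the central monomials correspond to the kernel of $1-w:\Lambda/\ell\Lambda\to Q/\ell Q$. The kernel has the same order as the cokernel, namely $n_w$.

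Thus $\mathcal B_\xi$ has $n_w$ simple modules, each of dimension $\delta=(\ell^{k+r}/n_w)^{1/2}$. Their projective covers have dimension $\ell^{D+r}/(n_w\delta)$, which is the stated number. ∎

**Lemma 2.** Let $r_w$ be the dimension of the fixed space of $w$. Then $n_w$ divides $\ell^{r_w}f_w^2$, where $f_w$ is an integer whose prime factors divide $\ell$, and

- $f_w=1$ in types $A,B,C,D,G_2$;
- $f_w\in\{1,3\}$ in types $F_4,E_6,E_7$;
- $f_w\in\{1,3,5,9\}$ in type $E_8$.

*Proof.* We have $n_w=\ell^{r_w}|Y/\ell Y|$, where $Y$ is the torsion subgroup of $Q/(1-w)\Lambda$.

By [Car], $w$ is a product of reflections in linearly independent roots $\theta_1,\dots,\theta_n$. The map $1-w$ is then a composite
$$\Lambda\to\mathbb Z^n\to\mathbb Z^n\to Q.$$
The first map is $\lambda\mapsto(\langle\lambda,\theta_i^\vee\rangle)_i$, the second is unitriangular, and the third sends the standard basis to the $\theta_i$. Hence $|Y|=ee^\vee$. Here $e$ is the index of $\sum\mathbb Z\theta_i$ in its saturation in $Q$, and $e^\vee$ is the analogous index for coroots.

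In type $G_2$ these indices involve only the primes 2 and 3, so $Y/\ell Y=0$. In the other types, roots and coroots agree up to powers of 2, so $e$ and $e^\vee$ have the same odd part.

The saturation is the root lattice of the parabolic subsystem $\Phi\cap\sum\mathbb Q\theta_i$. The closed subsystem $\Phi\cap\sum\mathbb Z\theta_i$ is obtained from that subsystem by Borel–de Siebenthal steps. Each step deletes a node with prime mark from an extended diagram, and changes the root lattice by that index. The steps of odd index are
$$F_4\supset A_2\tilde A_2,\quad E_6\supset3A_2,\quad E_7\supset A_5A_2,\quad E_8\supset A_8,\quad E_8\supset E_6A_2,$$
all of index 3, and $E_8\supset2A_4$, of index 5. Only $E_6A_2$ admits a further odd step, and it admits just one.

Take $f_w$ to be the odd part of $e$ if this has a common factor with $\ell$, and 1 otherwise. ∎

## 4. Proof of Theorem A

We use the following consequence of Sevostyanov's slice theorems.

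**Slice theorem.** For every conjugacy class $\mathcal O$ there are $s\in W$, a standard parabolic subgroup $P=LN$ whose Levi roots $\Phi_L$ are the roots fixed by $s$, and an element $g\in\mathcal O\cap\dot sP$, such that
$$Z_N(g)=1,\qquad \dim G-\dim\mathcal O=|s|+2D_L+r_s. \tag{1}$$
Here $N$ is the unipotent radical of $P$ and $D_L=|\Phi_L^+|$.

Indeed, the slice $\Sigma_s\subset\dot sP$ of [S2] has dimension $|s|+2D_L+r_s$. Conjugation $N\times\Sigma_s\to G$ is injective [S2, Propositions 2.1 and 2.2]. By [S3, Theorem 5.2], some $\Sigma_s$ meets $\mathcal O$ and has complementary dimension. In exceptional types, the proof of that theorem uses a computer calculation.

Fix $\mathcal O$ and these data.

**Step 1: choice of the central character.** Since $\dot s$ normalizes $L$, we have $PsP=BsP$. Hence the image of $\Omega_s$ in $G/P$ contains a dense open subset of the $P$-orbit of $gP$. Also, some $B$-conjugate of $g$ lies in the open set $N^-B$, because every $B$-orbit in $G/B$ meets $N^-B/B$.

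After replacing $g$ by a general $P$-conjugate, we may therefore assume that
$$g\in N^-B,\qquad gP=xP\ \text{ for some }x\in\Omega_s .$$
The condition $Z_N(g)=1$ is preserved. Choose $\eta$ with $\pi(\eta)=g$. By (F4) it suffices to treat a finite-dimensional $U_\eta$-module $V$.

Choose the ordering of the roots so that $\Phi_L^+$ comes first. Let $\mathcal N$ be the algebra generated by the remaining $n=D-D_L$ root vectors $F_\beta$. By (F1), it is an iterated Ore extension of $\mathbb C$, so it has finite global dimension [MR, 7.5.3]. It is free over $\mathbb C[z_1,\dots,z_n]$, where the $z_b$ are the elements $F_\beta^\ell-\eta(F_\beta^\ell)$ for $\beta\notin\Phi_L$.

By (F2), the $z_b$ are the pullbacks of coordinates on the open cell of $G/P$ under $\eta'\mapsto\pi(\eta')P$.

**Step 2: transversality.** The map $\mathcal O\to G/P$, $h\mapsto hP$, is a submersion at $g$. Indeed, the image of its differential is the image of $(1-\operatorname{Ad}g)\mathfrak g$ in $\mathfrak g/\operatorname{Ad}(g)\mathfrak p$. Under the Killing form, the annihilator of this image is the space of $g$-fixed vectors in $\operatorname{Lie}N$. That space is zero by (1).

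By (F4), there are therefore derivations $\partial_1,\dots,\partial_n$ of $U$, preserving $Z_0$, with $\eta(\partial_az_b)=\delta_{ab}$.

**Step 3: $V$ has finite projective dimension over $\mathcal N_\eta$.** The homomorphism
$$\exp\Big(\sum_a t_a\partial_a\Big):U\to U[[t_1,\dots,t_n]]$$
makes $\tilde V=V[[t_1,\dots,t_n]]$ a $U$-module. On it, $z_b$ acts by a scalar power series of the form $t_b+{}$(higher terms). So $z_1,\dots,z_n$ is a regular sequence on $\tilde V$, with quotient $V$.

The Koszul complex now gives $\operatorname{Tor}_i^{\mathcal N}(\mathcal N_\eta,\tilde V)=0$ for $i>0$. Hence a finite projective resolution of $\tilde V$ over $\mathcal N$ reduces to a finite projective resolution of $V$ over $\mathcal N_\eta$.

**Step 4: induction to the Borel subalgebra.** Define $\xi\in\operatorname{Spec}Z_{\mathcal B}$ by $x(\xi)=x$ and $t(\xi)=t(\eta)$. Then $\xi$ and $\eta$ agree on the $z_b$ and the $K_\mu^\ell$. So the algebra
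$$\mathcal C=\bigoplus_{\mu\in\Lambda/\ell\Lambda}\mathcal N_\eta K_\mu$$
is a subalgebra of both $U_\eta$ and $\mathcal B_\xi$.

The map $v\mapsto\ell^{-r}\sum_\mu K_\mu\otimes K_\mu^{-1}v$ embeds $V$ as a direct summand of $\mathcal C\otimes_{\mathcal N_\eta}V$. Thus $V$ has finite projective dimension over $\mathcal C$.

By (F1), $\mathcal B_\xi$ is a free right $\mathcal C$-module of rank $\ell^{D_L}$. Hence $\mathcal B_\xi\otimes_{\mathcal C}V$ has finite projective dimension. Since $\mathcal B_\xi$ is Frobenius, this module is projective.

By Proposition 1, $\ell^{\dim G-|s|}$ divides $n_s\,\ell^{2D_L}(\dim V)^2$. By Lemma 2 and (1), $\ell^{\dim\mathcal O}$ divides $(f_s\dim V)^2$. Therefore
$$\ell^{\frac12\dim\mathcal O}\ \big|\ f_s\dim V. \tag{2}$$
The number $f_s$ divides $b(\mathfrak g,\ell)$, which proves Theorem A. ∎

## 5. Five highest weight modules

Fix a row of Table 1.

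### The root data

Let $\Phi_H$ be the set of roots whose height is divisible by $p$. It is the root system of the centralizer of an element of order $p$ in the adjoint group. It has $\sum_i\lfloor e_i/p\rfloor$ positive roots, where the $e_i$ are the exponents of $\mathfrak g$. In the five cases these numbers are $6,9,18,36,20$. By Kac's classification of elements of finite order, they determine the types of $\Phi_H$ listed in Table 2.

Let $\omega$ be the coweight in Table 2, in Bourbaki numbering, and let $\mathfrak g=\bigoplus_j\mathfrak g_j$ be the grading it defines. From now on $L$ is the Levi subgroup with Lie algebra $\mathfrak g_0$, and $D_L=|\Phi_L^+|$. The type of $L$ is the label of $\mathcal O$, so $\mathcal O$ is the class of a regular unipotent element $u\in L$.

The last column describes the $\mathfrak g_j$ as modules over a principal $\mathfrak{sl}_2$ of $L$. In it, $n$ denotes the simple module of dimension $n$, and a dot denotes the tensor product.

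**Table 2.**

| $\mathfrak g,\ p$ | $\Phi_H$ | $\omega$ | $\mathfrak g_1;\ \mathfrak g_2;\ \dots$ |
|---|---|---|---|
| $F_4$, 3 | $A_2\tilde A_2$ | $\varpi_2^\vee$ | 2·(5+1); 5+1; 2 |
| $E_6$, 3 | $3A_2$ | $\varpi_4^\vee$ | 3·3·2; 3·3; 2 |
| $E_7$, 3 | $A_5A_2$ | $\varpi_4^\vee+\varpi_7^\vee$ | 3·3·2+3; 3·3+3·2; 3·3+2; 3·2; 3 |
| $E_8$, 3 | $A_8$ | $\varpi_4^\vee+\varpi_7^\vee$ | 3·3·2+3·2; 3·2·2+3·3; 3·3·2+2; 3·2·2+3; 3·2+3·2; 3·3; 3·2; 3; 2 |
| $E_8$, 5 | $2A_4$ | $\varpi_5^\vee$ | (7+3)·4; 5·(5+1); 5·4; 7+3; 4 |

The entries come from the standard gradings by a single node.

- For $E_n$ and node 4, the degree $j$ part is $\wedge^{j\bmod3}\mathbb C^3\otimes\wedge^{j\bmod2}\mathbb C^2\otimes\wedge^{j\bmod(n-3)}\mathbb C^{n-3}$, for $j$ up to the mark of the node. Adding node 7 splits $\mathbb C^{n-3}$ as $\mathbb C^3\oplus\mathbb C^{n-6}$, in degrees 0 and 1.
- For $E_8$ and node 5, the degree $j$ part is $\wedge^{2j\bmod5}\mathbb C^5\otimes\wedge^{j\bmod4}\mathbb C^4$, for $j\le5$.
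- For $F_4$ and node 2, the parts are $\mathbb C^2\otimes S^2\mathbb C^3$, $(S^2\mathbb C^3)^*$ and $\mathbb C^2$.

For $j>0$ put
$$h_j=\#\{\alpha\in\Phi_H:\omega(\alpha)=j\},\qquad k_j=\dim\mathfrak g_j^u .$$

**Lemma 3.** We have $\Phi_H\cap\Phi_L=\emptyset$, $\ \sum_jh_j=\sum_jk_j$, and $\prod_jj^{\,h_j-k_j}=1/f$.

*Proof.* Positive roots of $L$ have height less than $p$, which gives the first claim.

It follows that $\omega$ takes positive integer values on $\Phi_H^+$. So $\omega-\rho_H^\vee$ is dominant for $\Phi_H$. With short coroots of squared length 2, both $\omega$ and $\rho_H^\vee$ have squared lengths $6,\ 6,\ 39/2,\ 60,\ 20$ in the five cases. Hence $\omega=\rho_H^\vee$, and $h_j$ counts the roots of height $j$ in the root system $\Phi_H$.

The number $k_j$ counts the simple summands of $\mathfrak g_j$ in Table 2. We obtain:

| $\mathfrak g,\ p$ | $(h_j)$ | $(k_j)$ |
|---|---|---|
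| $F_4$, 3 | 4, 2, 0 | 3, 2, 1 |
| $E_6$, 3 | 6, 3, 0 | 5, 3, 1 |
| $E_7$, 3 | 7, 5, 3, 2, 1 | 6, 5, 4, 2, 1 |
| $E_8$, 3 | 8, 7, 6, 5, 4, 3, 2, 1, 0 | 7, 7, 6, 5, 4, 3, 2, 1, 1 |
| $E_8$, 5 | 8, 6, 4, 2, 0 | 7, 6, 4, 2, 1 |

In each row the only differences are $k_1=h_1-1$ and $k_f=h_f+1$. ∎

Let $\rho_H$ be half the sum of $\Phi_H^+$. Then $\rho_H-\rho\in Q$. In types $E_n$ this follows from $\rho_H=\omega$. In type $F_4$ both terms lie in $Q$.

### A character formula

Let $\zeta$ be a primitive $p$-th root of unity. Define $\sigma:\Lambda\to\mathbb C^*$ by $\sigma(\mu)=\zeta^{\langle\mu,2\rho^\vee\rangle}$. A root $\alpha$ satisfies $\sigma(\alpha)^2=1$ exactly when $\alpha\in\Phi_H$.

Let $\mathbf L$ be the simple highest weight $U_q$-module whose highest weight vector $v$ satisfies $K_\mu v=\sigma(\mu)q^{(\rho_H-\rho,\mu)}v$.

**Lemma 4.** $\displaystyle\operatorname{ch}\mathbf L=e^{\rho_H-\rho}\prod_{\alpha\in\Phi^+\setminus\Phi_H}(1-e^{-\alpha})^{-1}$.

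Modules of this kind occur in Mudrov's quantization of semisimple classes with non-Levi centralizer [Mu]. We give a proof by Jantzen's translation argument.

*Proof.* We may restrict to the subalgebra of $U_q$ with $\mu\in Q$. For $\lambda\in\Lambda$, let $M(\lambda)$ be the Verma module of highest weight $K_\mu\mapsto\sigma(\mu)q^{(\lambda-\rho,\mu)}$. Let $S(\lambda)$ be its simple quotient.

The factor of the Shapovalov determinant [DK, §1.9; Jo, Chapter 4] indexed by a root $\beta>0$ and an integer $m>0$ vanishes exactly when $\sigma(\beta)^2q^{2(\lambda,\beta)}=q^{m(\beta,\beta)}$. This means that $\beta\in\Phi_H$ and $\langle\lambda,\beta^\vee\rangle=m$. So the Jantzen sum formula is
$$\sum_{i>0}\operatorname{ch}M(\lambda)^i=\sum_{\beta\in\Phi_H^+,\ \langle\lambda,\beta^\vee\rangle>0}\operatorname{ch}M(s_\beta\lambda).$$
Consequently $M(\lambda)$ has finite length, with factors $S(w\lambda)$ for $w$ in the Weyl group $W_H$ of $\Phi_H$. A non-split extension of two distinct simple modules is a highest weight module or the dual of one. Hence the finite length weight modules with such factors decompose according to $W_H$-orbits in $\Lambda$.

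Put $\lambda=\rho_H$, and write $\operatorname{ch}S(\lambda)=\sum_{w\in W_H}c_w\operatorname{ch}M(w\lambda)$, with $c_1=1$. Let $\alpha$ be a simple root of $\Phi_H$. Choose a $\Phi_H$-dominant $\nu\in\Lambda$ whose stabilizer in $W_H$ is $\{1,s_\alpha\}$. Let $\Theta$ be the exact functor which tensors with the finite-dimensional simple module of extremal weight $\nu-\lambda$, and then projects to the orbit $W_H\nu$.

For $w,w'\in W_H$ we have $|w'\nu-w\lambda|\ge|\nu-\lambda|$, with equality only if $w'\nu=w\nu$. The Verma filtration of the tensor product therefore gives $\Theta M(w\lambda)=M(w\nu)$.

If $w\notin\{1,s_\alpha\}$, then $w\nu<\nu$, so $S(\nu)$ does not occur in $\Theta S(w\lambda)$. Since $\Theta M(s_\alpha\lambda)=M(\nu)$, the module $S(\nu)$ must occur in $\Theta S(s_\alpha\lambda)$.

By the sum formula, both $S(\lambda)$ and $S(s_\alpha\lambda)$ occur in $M(\lambda)$. But $S(\nu)$ occurs only once in $\Theta M(\lambda)=M(\nu)$. So $\Theta S(\lambda)$ is a quotient of $M(\nu)$ not containing $S(\nu)$, and is therefore zero.

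This gives $c_w+c_{ws_\alpha}=0$ for all $w$ and $\alpha$. Thus $c_w=\det w$, and the Weyl denominator formula for $\Phi_H$ finishes the proof. ∎

## 6. Proof of Theorem B

Assume that $p\mid\ell$. Put $\mathbf L_{\mathcal A}=U_{\mathcal A}v$ and $M=\mathbf L_{\mathcal A}/(q-\varepsilon)\mathbf L_{\mathcal A}$. The weight spaces of $\mathbf L_{\mathcal A}$ are free of finite rank over $\mathcal A$, so $M$ has the character given in Lemma 4.

The central elements $E_\beta^\ell$ kill $v$, so they kill $M$. Since $\sigma^\ell=1$, every $K_\mu^\ell$ acts on $M$ as 1. This is where the hypothesis $p\mid\ell$ is used.

Grade $U$ and $M=\bigoplus_{n\ge0}M_n$ by $\deg F_\beta=\omega(\beta)=-\deg E_\beta$ and $\deg v=0$. Put
$$A=\mathbb C[F_\beta^\ell:\omega(\beta)=0],\qquad R=\mathbb C[F_\beta^\ell:\omega(\beta)>0].$$

**Step 1: specializing $A$.** The module $M$ is finitely generated over $A\otimes R$, so each $M_n$ is finitely generated over $A$. Put $n_j=\dim\mathfrak g_j-h_j$. We claim that
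$$\sum_n\operatorname{rank}_A(M_n)\,t^n=\ell^{D_L}\prod_{j>0}(1-t^j)^{-n_j}. \tag{3}$$

To see this, grade further by height, with variable $z$. The rank of $M_n$ is the limit as $z\to1$ of the Hilbert series of $M_n$ divided by that of $A$. Now apply Lemma 4, using $\Phi_H\cap\Phi_L=\emptyset$. Each $\beta\in\Phi_L^+$ contributes $(1-z^{\ell\operatorname{ht}\beta})/(1-z^{\operatorname{ht}\beta})$, which tends to $\ell$. The other roots contribute the product in (3).

Call $a\in\operatorname{Spec}A$ *admissible* if every $M_n$ is locally free at $a$, and $a(F_\alpha^\ell)\neq0$ for all simple roots $\alpha$ of $L$. The other points lie in a countable union of hypersurfaces, so admissible points exist. Fix one, and put $\bar M=M/(\ker a)M$. This is a graded $U$-module with Hilbert series (3).

Extend $a$ to $\eta\in\operatorname{Spec}Z_0$ by sending the $E_\beta^\ell$ and the generators of $R$ to 0, and the $K_\mu^\ell$ to 1. By (F2), $u=\pi(\eta)$ is a regular unipotent element of $L$.

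Put $m_j=\dim\mathfrak g_j-k_j$ and $m=\sum_{j>0}m_j$. Then $d=D_L+m$.

**Step 2: lowering operators.** The element $E_\beta^\ell\in U_{\mathcal A}$ maps $\mathbf L_{\mathcal A}$ into $(q-\varepsilon)\mathbf L_{\mathcal A}$. So $E_\beta^\ell/(q-\varepsilon)$ induces an operator $\nabla_\beta$ on $M$, of degree $-\ell\omega(\beta)$. It satisfies
$$[\nabla_\beta,y]=\{E_\beta^\ell,y\}\qquad(y\in Z_0).$$

Suppose that $\omega(\beta)>0$ and $y\in A$. Then $\{E_\beta^\ell,y\}$ is an element of $Z_0$ of negative degree. It therefore lies in the ideal generated by the $E_\gamma^\ell$, and kills $M$. So $\nabla_\beta$ is $A$-linear and descends to $\bar M$.

On $\bar M$, the algebra $Z_0$ acts through its quotient $R$. Thus for $y\in R$, the commutator $[\nabla_\beta,y]$ is multiplication by an element of $R$ with constant term $\eta(\{E_\beta^\ell,y\})$.

**Step 3: a regular sequence.** The point $\eta$ is fixed by the $\mathbb C^*$-action defining the grading. For $j>0$, the parts of the cotangent space at $\eta$ of degrees $\ell j$ and $-\ell j$ are
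$$\mathcal F_j=\operatorname{span}\{F_\beta^\ell:\omega(\beta)=j\},\qquad\mathcal E_j=\operatorname{span}\{E_\beta^\ell:\omega(\beta)=j\}.$$
The Poisson bracket has degree zero. By (F2) and (F4), the rank of the pairing $\eta(\{\,,\})$ on $\mathcal E_j\times\mathcal F_j$ is the dimension of the corresponding graded part of $T_u\mathcal O\cong\mathfrak g/\mathfrak g^u$. This dimension is $m_j$.

We can therefore choose homogeneous elements $y_1,\dots,y_m\in R$, with $m_j$ of them in $\mathcal F_j$, and linear combinations $\nabla_1,\dots,\nabla_m$ of the $\nabla_\beta$, with two properties. First, $\deg\nabla_i=-\deg y_i$. Second, the matrix $C=([\nabla_i,y_{i'}])$ over $R$ has constant term the identity.

The determinant of $C$ is homogeneous of degree 0, so it equals 1. The operators $\nabla_i'=\sum_{i'}(C^{-1})_{ii'}\nabla_{i'}$ on $\bar M$ therefore satisfy
$$[\nabla_i',y_{i'}]=\delta_{ii'},\qquad\deg\nabla_i'=-\deg y_i<0 .$$

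In particular, $\nabla_i'$ acts locally nilpotently on $\bar M/(y_1,\dots,y_{i-1})\bar M$. Suppose that $y_i$ kills a nonzero vector $w$ of this quotient. Take the least $n$ with $(\nabla_i')^nw=0$. Then
$$0=(\nabla_i')^ny_iw=n(\nabla_i')^{n-1}w,$$
a contradiction. So $y_1,\dots,y_m$ is a regular sequence on $\bar M$.

**Step 4: the dimension.** Put $V=\bar M/(y_1,\dots,y_m)\bar M$. This is a $U$-module, because the $y_i$ are central. Its Hilbert series is
$$\ell^{D_L}\prod_{j>0}\frac{(1-t^{\ell j})^{m_j}}{(1-t^j)^{n_j}} .$$
By Lemma 3, $\sum m_j=\sum n_j$, so the series has a finite limit as $t\to1^-$. Its coefficients are nonnegative integers. Hence $V$ is finite-dimensional, and
$$\dim V=\ell^{D_L+m}\prod_jj^{\,m_j-n_j}=\ell^d\prod_jj^{\,h_j-k_j}=\frac{\ell^d}{f}.$$

Elements of $R$ of positive degree act nilpotently on $V$. So every composition factor of $V$ has central character $\eta$, and lies over $\mathcal O$. This already contradicts the conjecture.

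**Step 5: simplicity.** Let $f_s$ be the constant in (2) for the class $\mathcal O$. Summing (2) over the composition factors of $V$ gives $f\mid f_s$. The list in Lemma 2 then forces $f_s=f$. So each composition factor has dimension at least $\ell^d/f$, and $V$ is simple. ∎

## 7. Proof of Theorem C

Take $\ell=p$. Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Let $\mathfrak o\subset\mathbb C$ be the resulting valuation ring, with residue field $k$.

In §6, choose the admissible point $a$ so that all $a(F_\beta^p)$ lie in $\mathfrak o$, with residue 1 for the simple roots of $L$ and residue 0 otherwise. This is possible because a product of uncountable subsets of $\mathbb C$ is not contained in countably many hypersurfaces. Let $V$ be the resulting simple module. It is generated by the image of $v$.

**Integral forms.** Let $\mathcal A_0=\mathbb Z[q]_{(p,\,q-1)}$. Let $U_0^-$ be the $\mathcal A_0$-span of the ordered monomials in the $F_\beta$. We claim that it is a subalgebra.

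Each $(q_\beta-q_\beta^{-1})/(q-1)$ is a unit of $\mathcal A_0$. So by (F5), in the expansion of $F_\alpha F_\beta$, the coefficient of a monomial with $n$ factors lies in $(q-1)^{n-2}\mathcal A_0$. It is thus integral for $n\ge2$. For $n=1$ it is integral by Lusztig's PBW theorem. Hence the straightening relations (F1) hold over $\mathcal A_0$, which proves the claim.

At $q=1$ the $F_\beta$ become Chevalley basis vectors, up to sign. Writing $\mathfrak g_k=\operatorname{Lie}G_k=\mathfrak n_k^-\oplus\mathfrak h_k\oplus\mathfrak n_k^+$, we get $U_0^-\otimes k=U(\mathfrak n_k^-)$.

The nonzero structure constants are $\pm1,\pm2$, and $p$ is odd. So $\mathfrak n_k^-$ is generated by its simple root vectors. By Nakayama's lemma, applied in each weight, $U_0^-$ is generated by the $F_i$. The same statements hold for the analogous algebra $U_0^+$.

**Reduction.** The $F_\beta^p$ act on $V$ by scalars in $\mathfrak o$. Hence $\Gamma=\mathfrak o\,U_0^-v$ is finitely generated over $\mathfrak o$, and so it is free of rank $\dim V$.

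It is spanned by words in the $F_i$ applied to $v$. Put $\varepsilon_i=\varepsilon^{(\alpha_i,\alpha_i)/2}$. On each of these vectors, $K_{\alpha_i}$ acts by some power $\varepsilon_i^n$. So $H_i=[E_i,F_i]$ acts on it by the quantum integer $[n]_{\varepsilon_i}$, which lies in $\mathfrak o$ and has residue $n$. It follows that $\Gamma$ is stable under the $H_i$ and the $E_i$.

Thus $\bar V=\Gamma\otimes_{\mathfrak o}k$ carries actions of $\mathfrak n_k^\pm$ and commuting operators $\bar H_i$, with $\bar H_i^p=\bar H_i$ and
$$[\bar H_i,\bar E_j]=a_{ij}\bar E_j,\qquad[\bar H_i,\bar F_j]=-a_{ij}\bar F_j,\qquad[\bar E_i,\bar F_j]=\delta_{ij}\bar H_i,$$
where $(a_{ij})$ is the Cartan matrix.

The Lie algebra generated by $\mathfrak n_k^\pm$ and $\mathfrak h_k$ subject to these commutation relations is spanned by the three subalgebras, since their sum is stable under brackets with the generators. It maps onto $\mathfrak g_k$, so it equals $\mathfrak g_k$. Hence $\bar V$ is a $\mathfrak g_k$-module of dimension $p^d/f$.

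**The orbit.** The module $\bar V$ has a $p$-character $\chi$. It vanishes on $\mathfrak h_k\oplus\mathfrak n_k^+$, and is nonzero on the root space of $-\beta$ exactly when $\beta$ is a simple root of $L$.

As a $G_k$-module, $\mathfrak g_k^*$ is isomorphic to the Lie algebra of the adjoint group. Under this isomorphism, $\chi$ becomes a regular nilpotent element of the Levi subalgebra of type $L$. By [LS, Tables 22.1.1–22.1.4], its centralizer in the group has dimension $16,\ 24,\ 43,\ 80,\ 48$ in the five cases, as in characteristic zero. So the orbit of $\chi$ has dimension $2d$. ∎
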